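# The Lee–Huang–Yang formula for the binding energy of a dilute Bose gas, uniformly in the volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute to second order the energy needed to remove one particle from a dilute three-dimensional Bose gas. The result holds for every repulsive radial interaction of finite range, including hard spheres. It is uniform in the size of the box, from the Gross–Pitaevskii scale to the thermodynamic limit. Such expansions were previously known in the mean-field regime.

## 1. Result and previous work

Let $v:\mathbb R^3\to[0,\infty]$ be measurable, radial and supported in $|x|\le R$, with scattering length $a>0$. Let $E_n$ be the bosonic ground state energy of
$$H_n=-\sum_{i=1}^n\Delta_i+\sum_{i<j}v(x_i-x_j),$$
defined as a quadratic form on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$. The *binding energy* is $\mu_N=E_N-E_{N-1}$. Put $\rho=N/L^3$. Define $\mathfrak c=2.837\ldots$ by the expansion $\frac1{4\pi|x|}-\frac{\mathfrak c}{4\pi L}+o(1)$, as $x\to0$, of the mean-zero Green function of $\Lambda$.

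**Theorem 1.** *Fix $v$ and $c_0>0$. As $\rho\to0$, uniformly in $L\ge c_0(\rho a)^{-1/2}$,*
$$\mu_N=\frac{8\pi a(N-1)}{L^3}+\frac{8\pi\mathfrak c\,a^2\rho}{L}+\frac{4\pi a}{L^3}\sum_{0\ne p\in\frac{2\pi}L\mathbb Z^3}\Big(\frac{|p|}{\sqrt{p^2+16\pi a\rho}}-1+\frac{8\pi a\rho}{p^2}\Big)+o\big(\rho a\sqrt{\rho a^3}\big).\tag{1.1}$$

**Corollary 2.** *(a) Gross–Pitaevskii regime. On the unit torus, with the same interaction $N^2v(Nx)$ for $N$ and for $N-1$ particles,*
$$\mu_N=8\pi a+\frac{4\pi a}{N}\Big[2\mathfrak c a-2+\sum_{0\neq p\in2\pi\mathbb Z^3}\Big(\frac{|p|}{\sqrt{p^2+16\pi a}}-1+\frac{8\pi a}{p^2}\Big)\Big]+o(N^{-1}).$$

*(b) Large boxes. If $\rho\to0$ and $L\sqrt{\rho a}\to\infty$, at any rate, then*
$$\mu_N=8\pi a\rho\Big(1+\frac{32}{3\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big).$$
*The same expansion holds for both one-sided derivatives of the thermodynamic energy density $e(\rho)$.*

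Part (a) is the case $L=N$, rescaled. In (b), the sum in (1.1) is a Riemann sum, and $\int\big(\frac{|k|}{\sqrt{k^2+4}}-1+\frac2{k^2}\big)\frac{dk}{(2\pi)^3}=\frac8{3\pi^2}$. Summing over $N$ bounds the difference quotients of $e$, which gives the last assertion.

**Previous results.** Nam [11], following an idea of Bach [1], found the $1/N$ correction to $\mu_N$ in the mean-field regime, for bounded interactions of positive type. Boßmann, Leopold, Mitrouskas and Petrat [4] extended this to all orders and to trapped gases, still in the mean-field regime. They stated the Gross–Pitaevskii case as an open problem. Corollary 2(a) solves it for the homogeneous gas.

Known expansions of the total energy do not imply Theorem 1.

- In the Gross–Pitaevskii regime, $E_N$ is known through order $1$ [3] and order $N^{-1}\log N$ [5]. Subtracting two expansions would require precision $o(N^{-1})$.
- The Lee–Huang–Yang formula [9] for $e(\rho)$ is a theorem. The lower bound is due to Fournais and Solovej [7]. The upper bound is due to Yau and Yin [13] and, for hard cores and general potentials, to Basti, Brooks, Cenatiempo, Olgiati and Schlein [2]. Differentiating it by convexity would require relative precision $o(\rho a^3)$, and would still not control a single increment $E_N-E_{N-1}$.

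The recent preprints [12] treat condensation and depletion in the thermodynamic limit. The first of them uses the order-of-magnitude bound $\mu_N\le C\rho a$ to control local particle numbers, as we also do.

**Method.** We regard the squared ground state as a point process. We bound its correlation functions uniformly in the volume (§3) and use these bounds to control short distances (§4). A compactness argument then identifies the structure factor, and shows that $\nabla\log\Psi$ is close to the corresponding field of a Jastrow product (§§5–7). Finally we insert and remove one particle, as in [1, 11], but with correlations included (§§8–9). The argument gives no rate for the error term.

The only many-body theorem we use is the Lieb–Yngvason bound [10, Theorem 2.4]. For a fixed nonnegative radial potential of finite range and scattering length $a$, the Neumann energy of $n$ particles in a cube of side $l$ is at least
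$$4\pi an^2l^{-3}(1-CY^{1/17}),\qquad Y=4\pi na^3/(3l^3),\tag{1.2}$$
provided $Y$ is small and $l/a>C'Y^{-6/17}$.

## 2. Setting

### Reductions

It suffices to prove (1.1) along a subsequence of any given sequence $(N,L)$, so we pass to subsequences freely.

By monotone convergence of forms, the energies and scattering length of $\min(v,n)$ converge to those of $v$ as $n\to\infty$, for fixed $N,L$. We may therefore replace $v$ by $\min(v,n)$, with $n\ge1$ growing sufficiently fast along the sequence. No constant below depends on $\sup v$. Ground states are now unique, positive, $C^1$ and translation invariant, and they also minimize the energy without the symmetry constraint.

Choose the unit of length so that
$$4\pi a\rho=1.$$
Then $a\to0$, $a<R\le Ca$, and we may assume $L\to L_\infty\in(0,\infty]$. The error in (1.1) becomes $o(a)$. Let $\lambda_L$ give mass $L^{-3}$ to each nonzero point of $\frac{2\pi}L\mathbb Z^3$. Put $\lambda_\infty=(2\pi)^{-3}dk$ and $\lambda=\lambda_{L_\infty}$. Define
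$$\gamma_*=\tfrac12\big(\sqrt{1+4/k^2}-1\big),\qquad S_*=\frac1{1+2\gamma_*},\qquad \mathcal M=\frac{\mathfrak c}{2\pi L_\infty}+\int\Big(S_*-1+\frac2{k^2}\Big)d\lambda .$$
These satisfy
$$k^2\gamma_*(1+\gamma_*)=1,\qquad k^2\gamma_*(1+S_*)=2S_*,\qquad 2\gamma_*S_*=1-S_*.\tag{2.1}$$
We shall prove
$$\limsup\rho\,(\mu_{N+1}-2)\le\mathcal M\le\liminf\rho\Big(\mu_N-2\frac{N-1}N\Big).\tag{2.2}$$
Since $2=8\pi aN/L^3$, Theorem 1 follows by using the first inequality with $N-1$ in place of $N$.

Compactly supported functions on $\mathbb R^3$ are periodized when used on $\Lambda$. The ball of radius $t$ about $0$ is $B_t$. The symbol $o(1)$ refers to $a\to0$ with auxiliary parameters fixed.

### Pair functions

Let $f$ solve $-2\Delta f+vf=0$ with $f\to1$ at infinity. It is positive and radially nondecreasing, equals $1-a/|x|$ for $|x|\ge R$, and satisfies
$$0\le1-f\le a/|x|,\qquad|\nabla f|\le a/|x|^2,\qquad\textstyle\int|\nabla f|^2\le4\pi a.$$

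Fix a smooth radial probability density $\eta$ supported in $B_{1/4}$, and let $\sigma=\eta*\eta$. Fix a smooth radial $0\le\chi\le1$, equal to $1$ on $B_{1/2}$ and supported in $B_1$. Write $\eta_\delta=\delta^{-3}\eta(\cdot/\delta)$, $\sigma_\delta=\eta_\delta*\eta_\delta$, $\chi_\delta=\chi(\cdot/\delta)$ and $G=1/(4\pi|x|)$. For small $\delta$ set
$$h_\delta=G-\sigma_\delta*G,\qquad\gamma_\delta=\hat h_\delta=\frac{1-\hat\sigma_\delta}{k^2},\qquad u_\delta=\chi_\delta\Big(\log f+\frac a{|x|}\Big)-\frac{h_\delta}\rho .$$
By Newton's theorem, $h_\delta\ge0$ is supported in $B_{\delta/2}$. Also $0<\gamma_\delta\le C\min(\delta^2,k^{-2})$.

A *pair function* is $u=u_\delta-\psi/\rho$, with a fixed real radial $\psi\in C_c^\infty$. Its *profile* is $h=h_\delta+\psi$, and we write $\gamma=\hat h$. For two pair functions, $\rho(u-u')\to h'-h$ in $C_c^\infty$. Define
$$c(\gamma)=-\frac{\mathfrak c}{4\pi L_\infty}+\int(\gamma-k^{-2})\,d\lambda,\qquad I(\gamma)=-\frac{\mathfrak c}{4\pi L_\infty}+\int(k^2\gamma^2-k^{-2})\,d\lambda .$$
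Let $\bar h$ be the mean of $h$ on $\Lambda$. Fourier series and Green's formula give
$$\lim_{x\to0}(h-\bar h-G)=c(\gamma)+o(1),\qquad\lim_{t\to0}\Big(\int_{\Lambda\setminus B_t}|\nabla h|^2-\frac1{4\pi t}\Big)=I(\gamma)+o(1).\tag{2.3}$$

We need pair functions with $\gamma$ close to $\gamma_*$. Since
$$\gamma_*(k)=\frac1{2\pi}\int_0^4\sqrt{\frac{4-m}m}\,\frac{dm}{k^2+m},$$
its inverse Fourier transform $h_*$ is positive. For $\ell\ge1$, let $\gamma^\ell$ be the Fourier transform of $h_*\,\sigma(\cdot/\ell)/\sigma(0)$. It is the convolution of $\gamma_*$ with a Schwartz probability density of width $1/\ell$. Hence $\gamma^\ell\to\gamma_*$ for $k\neq0$, and
$$0\le\gamma^\ell\le C\min(|k|^{-1},k^{-2}),\qquad|\gamma^\ell-\gamma_*|\le C|k|^{-3}\quad(|k|\ge1).$$
Let $u_{\delta,\ell}$ be the pair function with $\hat\psi=\hat\sigma_\delta\gamma^\ell$. Then $\psi\ge0$, $\hat\psi\ge0$, and $u_{\delta,\ell}\le0$ for small $a$. By (2.1),
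$$\gamma_{\delta,\ell}-\gamma_*=(1-\hat\sigma_\delta)\gamma_*^2+\hat\sigma_\delta(\gamma^\ell-\gamma_*).$$
Dominated convergence gives
$$d(\gamma_{\delta,\ell})\to0\quad(\delta\to0,\ \ell\to\infty),\qquad d(\gamma)^2:=\int k^2(\gamma-\gamma_*)^2d\lambda.\tag{2.4}$$

Put $t_0=a^{3/5}$, so that $t_0^2|\log a|=o(a)$. A radial dyadic partition of unity gives
$$\nabla u=b_{\rm s}+\sum_tb_t,\qquad b_{\rm s}=\chi_{t_0}\nabla\log f,\qquad|b_t|+t|\nabla b_t|\le Ca/t^2.\tag{2.5}$$
Here $t=2^nt_0$ is bounded, and $b_t$ is odd and supported in $B_t$. For $u=u_\delta$ we have $t\le2\delta$, and $C$ is independent of $\delta$.

### Probabilistic notation

A *state* is a normalized, positive, symmetric, translation invariant $C^1$ function $\Psi$ on $\Lambda^N$. Sample $x_1,\dots,x_N$ from $\Psi^2$. We use two laws for a point $y$ and a configuration $X$:

- under $\mathbb P$, $y=x_N$ and $X=(x_1,\dots,x_{N-1})$;
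- under $\mathbb P_0$, $X=(x_1,\dots,x_N)$ and $y$ is independent and uniform.

The expectations are $\mathbb E,\mathbb E_0$ and the $L^2$ norms are $\|\cdot\|,\|\cdot\|_0$. Sums over $j$ run over $X$. We write
$$w_j=w(y-x_j),\qquad A^j=A(y,X\setminus x_j),\qquad\xi(w)=\rho^{-1/2}\sum_j(w_j-\bar w).$$
Let $S_\Psi$ be the measure whose density with respect to $\lambda_L$ is the structure factor $N^{-1}\mathbb E_0|\sum_je^{ikx_j}|^2$. Then
$$\|\xi(w)\|_0^2=\int|\hat w|^2dS_\Psi,\qquad J(w):=\sqrt\rho\,\mathbb E\,\xi(w)=\int\hat w\,d(S_\Psi-\lambda_L).$$
Under $\mathbb P$ define
$$s=\nabla_y\log\Psi,\quad Y_u=\sum_j(\nabla u)_j,\quad r_u=s-Y_u,\quad D_u=\|r_u\|^2,\quad T_u=\mathbb E\sum_{j\ne k}(\nabla u)_j\cdot(\nabla u)_k.$$
For $u=u_\delta$ we use the subscript $\delta$. Finally, let
$$\mathcal E=\frac\rho N\big(\langle\Psi,H_N\Psi\rangle-(N-1)\big).$$

## 3. Bounds on correlation functions

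Let $\rho^{(k)}=\frac{N!}{(N-k)!}\int\Psi^2dx_{k+1}\cdots dx_N$. A sequence of states is *regular* if, for small $a$,
$$\rho^{(k)}(x_1,\dots,x_k)\le(C\rho)^kf(x_1-x_2)^2\qquad(2\le k\le\sqrt\rho).\tag{R}$$
By symmetry, $f(x_1-x_2)^2$ may be replaced by $f(x_1-x_2)f(x_1-x_3)$. Thus up to two factors $\nabla\log f$ in an expectation can be estimated as $\nabla f$.

**Lemma 3.** *We have $\mu_{n+1}\le3$ for $n\le N$, and the ground states are regular. The Jastrow states $\Psi\propto\exp\sum_{i<j}u_{\delta,\ell}(x_i-x_j)$ are regular, with a constant depending on $\ell$ but not on $\delta$.*

*Proof. Step 1: insertion.* Multiply the $n$-particle ground state by a Lipschitz function $F(y,X)$. The ground state representation gives
$$\mu_{n+1}\le\frac{\mathbb E_0\big(|\nabla F|^2+\sum_jv_jF^2\big)}{\mathbb E_0F^2},\tag{3.1}$$
where $\nabla$ acts on all variables. Following Dyson [6], let
$$f_{\rm s}=\min(1,f/f(t_0)),\qquad F_{\rm s}=\min_jf_{\rm s}(y-x_j),\qquad q=2|\nabla f_{\rm s}|^2+vf_{\rm s}^2.$$
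Then
$$|\nabla F_{\rm s}|^2+\sum_jv_jF_{\rm s}^2\le\sum_jq_j,\quad\rho\int q=\frac2{1-a/t_0},\quad1-F_{\rm s}^2\le\sum_j(1-f_{\rm s}^2)_j,\quad\rho\int(1-f_{\rm s}^2)\le Ct_0^2.\tag{3.2}$$
Taking $F=F_{\rm s}$ gives $\mu_{n+1}\le3$.

*Step 2: a subsolution.* For the $N$-particle ground state put $g=\sqrt{\rho^{(k)}}$. Multiply the Schrödinger equation by $\Psi$ and integrate over $N-k$ variables. Use $H_{N-k}\ge E_N-3k$, drop the interaction between the two groups, and bound $|\nabla g|$ by Cauchy–Schwarz. This is the argument of [8], and it gives
$$H_kg\le3kg\quad\text{a.e.}\tag{3.3}$$

*Step 3: local moments.* Tile $\Lambda$ by cubes of side $L/\lceil L\rceil$. Let $n_Q$ count the particles in a tile $Q\ni0$, and let $\nu_k$ be its $L^k(\Psi^2)$ norm. By Minkowski's and Hölder's inequalities and translation invariance,
$$\int\rho^{(k)}\prod_{i\le k}e^{-|x_i-z_i|}\le(C\nu_k)^k\quad\text{for all }z_i.\tag{3.4}$$
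We claim that $\nu_k\le4k$ for $k=\lceil A\rho\rceil$, where $A$ is a large constant. We may assume $k\le N$.

Put $\phi=g\,e^{-\sum|x_i|}$. By (3.3), $\langle\phi,H_k\phi\rangle\le4k\int\phi^2$. Apply (1.2) to the fixed potential that equals $\min(v,1)$ in the original units. For small $a$, the Neumann energy of $n\in[\rho,k]$ particles in a tile is at least $cn^2/\rho$, with $c$ independent of $A$.

By Neumann bracketing, under the probability measure proportional to $\phi^2$, each tile contains on average at most $C\sqrt{k\rho}$ particles. It therefore contains $x_1$ with probability at most $CA^{-1/2}$. So the mean of $|x_1|$ is at least $cA^{1/6}$. Jensen's inequality and (3.4) give
$$\int_{Q^k}\rho^{(k)}\le C^k\int\phi^2\le C^ke^{-ckA^{1/6}}\int\phi^2e^{\sum|x_i|}\le4^{-k}\nu_k^k$$
for large $A$. The claim follows from $n^k\le(2k)^k+2^kn(n-1)\cdots(n-k+1)$. In particular, $\nu_k\le C\rho$ for all $k\le\sqrt\rho$.

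*Step 4: pointwise bounds.* Let $k\le\sqrt\rho$. By (3.3), $g\le e^{3k}e^{\Delta}g$. Jensen's inequality and (3.4) yield $\rho^{(k)}\le e^{6k}e^\Delta\rho^{(k)}\le(C\rho)^k$.

On the region where $x=x_1-x_2$ satisfies $|x|<2R$, let $\phi=f(x)(2-|x|^2/4R^2)$. Since $f$ is radially nondecreasing,
$$(-\Delta+v(x))\phi\ge3f/R^2>3k\phi.$$
Also $\phi\ge1/2$ on the boundary. The maximum principle for $g/\phi$ gives $g\le4f\sup g$ in this region. Outside it, $f\ge1/2$. This proves (R).

*Step 5: Jastrow states.* Given at most $N$ points, the set of $y$ at distance greater than $2R$ from all of them has volume $(1-O(a^2))L^3$. Moreover $\rho\int_{|x|>2R}|u|\le C_\ell$. Jensen's inequality on that set gives
$$L^{-3}\int e^{2\sum_ju_j}dy\ge c_\ell.\tag{3.5}$$
The partition functions thus satisfy $Z_{n+1}\ge c_\ell L^3Z_n$. Since $u\le0$ and $e^u\le2f$, (R) follows. ∎

## 4. Short distances

In this section the sequence is regular. Radii are bounded by a fixed number, on which constants may depend. Constants do not depend on $\delta$ unless indicated.

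For a ball $B$ of radius $t$, let $\mathcal N=\sum_j(1_B)_j$. We write $\mathcal N_t$ if $B=B_t$. Under either law, (R) bounds the $k$-th factorial moment of $\mathcal N$ by $C(C\rho t^3)^k$ for $k\le\sqrt\rho-1$. If also $k\le m/2$, then $\mathcal N>m$ has probability at most $C(2C\rho t^3/m)^k$. Set
$$m_t=C_1(1+\rho t^{5/2}+\rho t^3)$$
with $C_1$ large. Take $k=\lfloor C_1/2\rfloor$ if $t\le a^{3/8}$, and $k=\lfloor a^{-1/20}\rfloor$ otherwise. This gives
$$\mathbb P(\mathcal N>m_t)+\mathbb P_0(\mathcal N>m_t)\le a^{100}.\tag{4.1}$$
Whenever we replace $\mathcal N$ by $m_t$ in a polynomial expression in counts and linear statistics, the error is $O(a^{10})$, by Cauchy–Schwarz and the moment bounds. We omit such errors.

Define
$$\omega(t)=\sup_{|z|\le t}\|\Psi(x_1+z,x_2,\dots)-\Psi\|_{L^2(\Lambda^N)},\qquad M=1+\sup_{a\le t\le1}\frac{\omega(t)}{\sqrt{at}}.$$
The function $\omega$ is subadditive. By Cauchy–Schwarz, for $|z|\le t$ and $t\in[a,1]$,
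$$|\mathbb EA(y+z,X)-\mathbb EA(y,X)|\le M\sqrt{at}\,\big(\|A(y+z,X)\|+\|A\|\big).\tag{4.2}$$

An *atom of scale $t$* is a function with integral zero, bounded by $1$ and supported in a ball of radius $t$. Given $w$, replace it by its mean on $B_t$, and take differences for successive dyadic $t$. This writes $w$ as a sum of multiples of atoms, plus a constant on the largest ball. The coefficient at scale $t$ is at most
$$C\Big(\sup_{t/2\le|x|\le t}|w|+t^{-3}\int_{B_t}|w|\Big).\tag{4.3}$$

**Lemma 4.** *Let $B$ have radius $t\ge a$, and let $\Psi^{(j)}$ be the average of $\Psi$ over $x_j\in y-B$. Then*
$$\sum_j\int(1_B)_j|\Psi-\Psi^{(j)}|^2\le CM^2m_tat.\tag{4.4}$$
*For an atom $w$ supported in $B$ and any $A$,*
$$\Big|\mathbb E\sum_jw_jA^j\Big|\le CM\sqrt{m_tat}\,\Big(\mathbb E\sum_j(1_B)_j|A^j|^2\Big)^{1/2}.\tag{4.5}$$
*For an atom of any scale $t>0$,*
$$\|\xi(w)\|+\|\xi(w)\|_0\le Ct^{3/2}(1+Mt^{3/2}).\tag{4.6}$$

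*Proof.* The left side of (4.4) is at most
$$\frac{N-1}{|B|}\int_{|z|\le2t}\int1_B(x_N-x_1)|\Psi(x_1+z,\dots)-\Psi|^2\,dx\,dz.$$
By symmetry, replace $(N-1)1_B(x_N-x_1)$ by $\sum_{i\ge2}1_B(x_i-x_1)$. By (4.1), applied to both the shifted and the unshifted density, this count may be replaced by $m_t$. This proves (4.4).

Since $\int w=0$ and $A^j$ does not depend on $x_j$, we may replace $\Psi^2$ by $(\Psi-\Psi^{(j)})(\Psi+\Psi^{(j)})$ on the left of (4.5). Cauchy–Schwarz then proves (4.5). Both estimates also hold for $\mathbb P_0$, where integration over $y$ produces the factor $\rho|B|\le m_t$ directly.

For (4.6), let $\Phi=\sum_jw_j$. If $t\le a^{1/3}$, (R) gives $\mathbb E\Phi^2\le C\rho t^3$. Otherwise write $\Phi^2=\sum_jw_j^2+\sum_jw_j\Phi^j$. By (4.5),
$$\mathbb E\Phi^2\le C\rho t^3+CM\sqrt{m_tat}\,(m_t\mathbb E\Phi^2+\rho t^3)^{1/2}.$$
Here $m_t\le C\rho t^{5/2}$, so $\mathbb E\Phi^2\le C\rho(t^3+M^2t^6)$. The same argument applies to $\mathbb E_0$. ∎

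**Lemma 5.** *For $\delta$ small, depending only on the constant in (R), and then $a$ small,*
$$M\le C\big(\delta^{-1/2}+\sqrt{\rho D_\delta}\big).$$

*Proof.* Let $a\le t\le\delta$ and $|z|\le t$. Put $\tilde u=u_\delta1_{|x|>2R}$ and $\mathcal U(y)=\sum_j\tilde u_j$. Call $(y,X)$ good if the segment $[y,y+z]$ stays farther than $2R$ from every $x_j$, and $|\mathcal U|\le C$ on the segment.

For each of the densities $\Psi(y,X)^2$ and $\Psi(y+z,X)^2$, the first condition fails with probability at most $C\rho R^2t\le Cat$. The second fails with probability $O(a^{10})$. To see this, apply (4.1) to balls of dyadic radii $t'\in[a,2]$ centred on an $a$-net of the segment, and use $\sum_{t'}m_{t'}a/t'\le C$.

On a good segment, $\nabla_y(e^{-\mathcal U}\Psi)=e^{-\mathcal U}r_\delta\Psi$. Hence
$$|\Psi(y+z)-\Psi(y)|\le C\rho^{-1/2}|\xi(W)|\Psi(y)+Ct\int_0^1|r_\delta\Psi|(y+\theta z)\,d\theta,$$
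where $W=\rho(\tilde u(\cdot+z)-\tilde u)$.

The function $W$ has integral zero and support in $B_{2\delta}$. It is bounded by $C/|x|+C/|x+z|$, and by $Ct/|x|^2$ for $|x|\ge Ct$. Use (4.3), treating the two singularities separately below scale $t$. The coefficients at scale $t'$ are at most $C\min(1/t',t/t'^2)$. So (4.6) gives $\|\xi(W)\|\le C\sqrt t(1+M\delta^{3/2})$, and
$$\omega(t)/\sqrt{at}\le C\big(1+M\delta^{3/2}+\sqrt{\delta\rho D_\delta}\big)\qquad(a\le t\le\delta).$$
Subadditivity extends this to $t\le1$ at the cost of a factor $2\delta^{-1/2}$. The resulting term $C\delta M$ is absorbed on the left. ∎

**Lemma 6.** *Let $A=\Theta(\xi(\nabla\varphi))$, taken componentwise, where $\varphi$ lies in a bounded subset of $C_c^\infty$ and $\Theta$ is $1$-Lipschitz with $\Theta(0)=0$. Then*
$$\rho|T_\delta|\le(C\delta^{1/2}+o(1))M^2,\qquad\sqrt\rho\,\Big|\mathbb E\sum_j(\nabla u_\delta)_j\cdot A^j\Big|\le(C\delta+o(1))M\|A\|+o(1)M.$$

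*Proof.* Use the decomposition (2.5). By (R), the term of $T_\delta$ with two factors $b_{\rm s}$ is $O(t_0^2)$. For any field $Z$, exchanging $y$ and $x_j$ and using oddness gives
$$\mathbb E\sum_j(b_{\rm s})_j\cdot Z^j=\tfrac12\mathbb E\sum_j(b_{\rm s})_j\cdot\big(Z(y,X\setminus x_j)-Z(x_j,X\setminus x_j)\big).$$
We have $\rho\int|x|f|b_{\rm s}|\le Ct_0^2$. Thus (R) bounds this expression by $Ct_0^2\rho\int|\nabla b_t|\le Ct_0^2$ when $Z=\sum_k(b_t)_k$. When $Z=A$, it gives $C_\varphi t_0^2\sqrt\rho$. All terms involving $b_{\rm s}$ therefore contribute $o(1)$ to the two bounds.

Let $T_{t',t}$ be the term with factors $b_{t'}$ and $b_t$, where $t'\le t$. By (4.5),
$$|T_{t',t}|\le Cat'^{-2}M\sqrt{m_{t'}at'}\;Q^{1/2},\qquad Q=\mathbb E\sum_j(1_{B_{t'}})_j\Big|\sum_{k\neq j}(b_t)_k\Big|^2.$$
By (4.6), $Q\le Cm_{t'}M^2a/t$. Hence
$$\rho|T_{t',t}|\le CM^2am_{t'}t'^{-3/2}t^{-1/2}.$$
For $t'\ge a^{2/5}$ this is at most $CM^2t't^{-1/2}$, which sums to $CM^2\delta^{1/2}$. For $t'<a^{2/5}$ it is at most $CM^2a^{1/10}t^{-1/2}$. In the latter range, (R) also gives $Q\le C\rho t'^3(t^2+a/t)$, and so $\rho|T_{t',t}|\le CM(t+a^{1/5})$. The smaller of these two bounds is $O(M^2a^{1/15})$, and there are $O(\log^2a)$ terms.

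Finally, (4.5) gives
$$\sqrt\rho\,\Big|\mathbb E\sum_j(b_t)_j\cdot A^j\Big|\le CMam_tt^{-3/2}(\|A\|+o(1)),$$
and $\sum_tam_tt^{-3/2}\le C(a^{1/10}+\delta)$. ∎

Integration by parts gives $2\mathbb E(s\cdot Z)=-\mathbb E\operatorname{div}_yZ$. Applying this with $Z=Y_\delta$ yields the energy identity
$$\mathcal E=\rho D_\delta-\rho T_\delta+\int\hat\sigma_\delta\,d(S_\Psi-\lambda_L)+\rho^{-1}\mathbb E\sum_jU_j,\tag{4.7}$$
where $U=\rho^2(\frac12v-\Delta u_\delta-|\nabla u_\delta|^2)-\rho\sigma_\delta$.

With $p=\sigma_\delta*G$, the scattering equation gives $U=-2\rho\nabla\log f\cdot\nabla p-|\nabla p|^2$ on $B_{\delta/2}$. Outside this ball, $u_\delta=-\frac12\rho^{-2}\chi_\delta G^2+O(a^3)$, and the expansion can be differentiated. Thus
$$f|U|\le C_\delta|x|^{-2},\qquad U\to\tfrac12\Delta(\chi_\delta G^2)-|\nabla h_\delta|^2\ \text{ locally uniformly off }0.\tag{4.8}$$
By (2.3), the limit has integral $-I(\gamma_\delta)$. By (R), the last term of (4.7) is bounded for fixed $\delta$.

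## 5. Limits of density fluctuations

Call a regular sequence *tame* if $M$ is bounded and $\int\hat\sigma_\delta\,dS_\Psi=\|\xi(\eta_\delta)\|_0^2$ is bounded for some fixed $\delta>0$. In this section the sequence is tame. Symmetry of $\Psi$ gives, for any $w$ and $A$,
$$\int w(z)\,\mathbb EA(y+z,X)\,dz=\rho^{-1}\mathbb E_0\sum_jw_jA^j.\tag{5.1}$$

**Lemma 7.** *For $w$ supported in a fixed ball,*
$$\|\xi(w)\|+\|\xi(w)\|_0+|J(w)|\le C\sup|w|.$$
*If $|w(x)|\le|x-z|^{-1}1_{|x-z|\le t}$ with $|z|,t\le1$, the left side is at most $C\sqrt t$.*

*Proof.* A bounded $w$ is a multiple of $\eta_\delta$ plus a multiple of an atom, so (4.6) bounds $\|\xi(w)\|_0$. By (5.1) with $A=\xi(\eta)^2$, and by (4.1), some translate of $\eta$ by at most $1$ has bounded $\|\xi(\cdot)\|$. The same decomposition then bounds $\|\xi(w)\|$.

For singular $w$, the coefficients (4.3) are at most $C\min(1/t',t^2/t'^3)$. Summing (4.6) over $t'$ gives $C\sqrt t$.

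In both cases, (4.2) bounds $J(w)-J(\sigma*w)$ by the norms just estimated, and $|J(\sigma*w)|\le C\int|w|$. ∎

Taking $w=\eta_t$ gives
$$S_\Psi(|k|\le K)\le CK^3\qquad(K\ge1).\tag{5.2}$$
Lemma 7 and (R) also give a law of large numbers. Suppose $w_a\to w$ locally uniformly off $0$, the supports are bounded, and $f|w_a|\le C|x|^{-2}$. Then
$$\rho^{-1}\sum_j(w_a)_j\to\int w\quad\text{in }L^1(\mathbb P).\tag{5.3}$$

Pass to a subsequence on which $S_\Psi$ converges vaguely to a measure $S$. By (5.2), integrals of Schwartz functions converge. By Lemma 7 and a diagonal argument, we may also assume that the variables $\xi(\varphi)$, $\varphi\in C_c^\infty$, converge jointly in law under $\mathbb P_0$.

The limit field is stationary. By the Bochner–Schwartz theorem, its second moments are $\int|\hat\varphi|^2dS_b$ for an even positive measure $S_b$. By Fatou's lemma, the difference between the quadratic forms of $S$ and $S_b$ is nonnegative. Bochner–Schwartz applied to this difference gives
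$$S_b\le S.$$
The measure $S-S_b$ records variance carried by rare events. If it vanishes, each $\xi(\varphi)^2$ is uniformly integrable under $\mathbb P_0$.

The limit law under $\mathbb P$ is the same. Indeed, translating $y$ by at most $\epsilon$ changes $\xi(\varphi)$ by $O(\epsilon)$ in $L^2$. Apply (5.1) with $w=\eta_\epsilon$ to bounded Lipschitz functions of the fields. The weight $\rho^{-1}\sum_j(\eta_\epsilon)_j$ tends to $1$ in $L^2$, and it is bounded outside the event in (4.1). Letting $\epsilon\to0$ proves the assertion. Taking $A=\xi(\varphi)^2$ in the same argument shows that
$$S=S_b\quad\Longrightarrow\quad\|\xi(\varphi)\|^2\to\int|\hat\varphi|^2dS.\tag{5.4}$$
In that case uniform integrability also holds under $\mathbb P$.

Let $\Theta_\kappa(x)=\kappa\tanh(x/\kappa)$. In formulas containing $\kappa$, $o(1)$ means first $a\to0$ and then $\kappa\to\infty$.

**Lemma 8.** *For real even $\varphi\in C_c^\infty$ and $A=\Theta_\kappa(\xi(\nabla\varphi))$,*
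$$2\sqrt\rho\,\mathbb E(r_\delta\cdot A)=\int k^2\hat\varphi\,(dS_b-d\lambda+2\gamma_\delta\,d\lambda)+O\big(\delta\|k\hat\varphi\|_{L^2(S)}\big)+o(1).\tag{5.5}$$

*Proof.* Taylor's formula gives
$$A_i-A_i^j=\rho^{-1/2}\Theta_\kappa'(\xi(\partial_i\varphi))(\partial_i\varphi)_j+O(\rho^{-1}).\tag{5.6}$$
We have $2\sqrt\rho\,\mathbb E(s\cdot A)=-\sqrt\rho\,\mathbb E\operatorname{div}A$ and $|\operatorname{div}A|\le\sum_i|\xi(\partial_i^2\varphi)|$. By (4.2), averaging over translations with weight $\eta_\epsilon$ costs $O(\sqrt\epsilon)$, uniformly in $\kappa$. By (5.1) and (5.6), the averaged expression is
$$\rho^{-1/2}\mathbb E_0\sum_j(\nabla\eta_\epsilon)_j\cdot A^j=\mathbb E_0\big(\xi(\nabla\eta_\epsilon)\cdot A\big)-\int_\Lambda\nabla\eta_\epsilon\cdot\nabla\varphi+o(1).$$
For fixed $\kappa$ the field $A$ is bounded, so convergence in law applies. The right side is therefore $\int k^2\hat\eta_\epsilon\hat\varphi\,d(S_b-\lambda)+o(1)$. Now let $\epsilon\to0$.

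Next, (5.6) and (5.3) give
$$\sqrt\rho\,\mathbb E\sum_j(\nabla u_\delta)_j\cdot(A-A^j)=-\int k^2\gamma_\delta\hat\varphi\,d\lambda+o(1).$$
Lemma 6 bounds the remaining part of $\sqrt\rho\,\mathbb E(Y_\delta\cdot A)$, since $\|A\|^2=\int k^2\hat\varphi^2dS_b+o(1)$. ∎

Given a pair function $u$ and any small $\delta$, take $\varphi=h_\delta-h$, and put $\beta=\gamma-\gamma_\delta=-\hat\varphi$. Insert
$$\rho D_\delta=\|\sqrt\rho\,r_\delta-A\|^2+2\sqrt\rho\,\mathbb E(r_\delta\cdot A)-\|A\|^2$$
into (4.7). Lemmas 6 and 8, together with (4.8) and (5.3), give
$$\begin{aligned}\mathcal E={}&\|\sqrt\rho\,r_\delta-A\|^2+\int\hat\sigma_\delta\,d(S-S_b)+\int(1-k^2\gamma-k^2\beta^2)\,d(S_b-\lambda)\\&-I(\gamma)+O\big(\delta^{1/2}+\delta\|k\beta\|_{L^2(S)}\big)+o(1).\end{aligned}\tag{5.7}$$
By (5.2), the $O$-term is $O(\delta^{1/2})$ for fixed $u$. It is also $O(\delta^{1/2})$ for $u=u_{\delta,\ell}$, uniformly in $\ell$. If $S=S_b$, uniform integrability shows that the first term equals $\rho D_u+o(1)$.

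In particular, suppose $S=S_b=\mathsf S\lambda$ with $|\mathsf S-1|\le C\min(1,k^{-2})$. Letting $\delta\to0$ with $u$ fixed, we obtain
$$\mathcal E=\rho D_u+\int(1-k^2\gamma-k^2\gamma^2)(\mathsf S-1)\,d\lambda-I(\gamma)+o(1).\tag{5.8}$$

## 6. An energy upper bound

**Proposition 9.** *The ground states satisfy $\limsup\mathcal E\le-I(\gamma_*)$.*

*Proof.* Fix $\ell$, take $\delta$ sufficiently small, and let $\Psi$ be the Jastrow state of $u=u_{\delta,\ell}=u_\delta-\psi/\rho$. Then $r_u=0$ and $\gamma>0$ everywhere.

*Step 1: $M$ is bounded.* Let $A=\sqrt\rho\,r_\delta=-\xi(\nabla\psi)$. Integration by parts gives
$$2\|A\|^2=-\int k^2\hat\psi\,d(S_\Psi-\lambda_L)-2\sqrt\rho\,\mathbb E(Y_\delta\cdot A).$$
Since $\hat\psi\ge0$, Lemma 6 and (R) bound the right side by
$$C_{\delta,\ell}+(C_\ell\delta+o(1))M(1+\|A\|).$$
Lemma 5 gives $M\le C_\ell(\delta^{-1/2}+\|A\|)$. For small $\delta$, both $\|A\|$ and $M$ are therefore bounded. In the remaining steps constants may depend on $\delta,\ell$.

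*Step 2: tameness.* Let $\tilde u=u1_{|x|>2R}$, $w=-\rho\tilde u$ and $\zeta=-\rho^{-1/2}\xi(w)$. Write $\operatorname{Av}$ for the average over $y\in\Lambda$ at fixed $X$. Then $\operatorname{Av}\zeta=0$ and $\zeta\le C$.

Given $X$, the density of $y$ under $\mathbb P$ is proportional to $e^{2\sum u_j}\le e^{2\sum\tilde u_j}\le1$. These two weights agree unless $y$ is within $2R$ of some $x_j$. By (R) and (3.5), changing the weight in the numerator of $\mathbb E\zeta$ costs $O(a^2)$. Hence
$$-J(w)=\rho\,\mathbb E\zeta\ge\rho\,\mathbb E\,\frac{\operatorname{Av}\big(\zeta(e^{2\zeta}-1)\big)}{\operatorname{Av}e^{2\zeta}}-Ca\ge-Ca.\tag{6.1}$$

Write $w=w^\circ+(\int w)\sigma$, where $\int w\to\gamma(0)>0$. By (4.3) and (4.6), $\xi(w^\circ)$ and its translates are bounded in both $L^2$ norms. Then (4.2) and Cauchy–Schwarz give
$$|J(w^\circ)|\le C+|J(\sigma*w^\circ)|\le C+C\Big(\int\hat\sigma\,dS_\Psi\Big)^{1/2}.$$
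Since $J(w)\le Ca$, the integral $\int\hat\sigma\,dS_\Psi$ is bounded. The sequence is tame.

*Step 3: the limit measures.* Use Lemma 8 with a new parameter $\delta'$. Here $\sqrt\rho\,r_{\delta'}=-\xi(\nabla(h-h_{\delta'}))+o(1)$ in $L^2$. So the left side of (5.5) tends to $-2\int k^2\hat\varphi(\gamma-\gamma_{\delta'})\,dS_b$. Letting $\delta'\to0$ shows that $(1+2\gamma)S_b=\lambda$ away from $k=0$. Thus
$$S\ge S_b\ge S_J:=\lambda/(1+2\gamma).$$

Return to (6.1). With $y$ resampled uniformly, $\zeta\to0$ and $\operatorname{Av}e^{2\zeta}\to1$ in probability. By Lemma 7, $\sqrt\rho\,\zeta$ differs from $-\xi(\sigma_t*h)$ by $O(\sqrt t)+o(1)$ in $L^2$. Here $X$ has one particle fewer than under $\mathbb P_0$, which changes these fields by $o(1)$ in $L^2$. Fatou's lemma, followed by $t\to0$, gives
$$\liminf(-J(w))\ge2\int\gamma^2dS_J.$$
Lemma 7 also gives $J(w)=\int\hat\sigma_t\gamma\,d(S-\lambda)+O(\sqrt t)+o(1)$. Since $\lambda-S_J=2\gamma S_J$, we conclude that
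$$\int\hat\sigma_t\gamma\,d(S-S_J)\le C\sqrt t.$$
Letting $t\to0$ proves $S=S_b=S_J$.

*Step 4: the energy.* Apply (5.8) with $D_u=0$ and $\mathsf S=(1+2\gamma)^{-1}$. By (2.1),
$$\mathcal E\to-I(\gamma_*)+\int\frac{k^2(\gamma-\gamma_*)^2}{1+2\gamma}\,d\lambda.$$
The variational principle and (2.4) finish the proof. ∎

## 7. The ground state

From now on $\Psi$ is the ground state of $H_N$.

**Proposition 10.** *The sequence is tame, $S=S_b=S_*\lambda$, and $\mathcal E\to-I(\gamma_*)$. For every pair function,*
$$\rho D_u\to\int k^2(\gamma-\gamma_*)^2S_*\,d\lambda,\qquad\rho T_u\to\int k^2\gamma^2(S_*-1)\,d\lambda.\tag{7.1}$$

*Proof.* For small fixed $\delta$, Lemmas 5 and 6 give $\rho|T_\delta|\le\frac12\rho D_\delta+C_\delta$. By (4.7),
$$\tfrac12\rho D_\delta+\int\hat\sigma_\delta\,dS_\Psi\le\mathcal E+C_\delta.$$
Proposition 9 and Lemma 5 now show that the sequence is tame. We may assume $\mathcal E\to\mathcal E_\infty\le-I(\gamma_*)$.

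Use (5.7) with $u=u_{\delta,\ell}$. Let $\Delta_{\delta,\ell}\ge0$ be the iterated upper limit of its first term. The function $1-k^2\gamma-k^2\beta^2$ is bounded by $C\hat\sigma_\delta$ and equals $1$ at $k=0$. For $k\ne0$ it converges, as $\ell\to\infty$, to
$$w_\delta=\hat\sigma_\delta(1-\hat\sigma_\delta)k^2\gamma_*^2.$$
Set $w_\delta(0)=0$. Then
$$0\le w_\delta\le C\delta^2\hat\sigma_\delta,\qquad|w_\delta-\hat\sigma_\delta\gamma_\delta|\le C\min(\delta^2,k^{-2})\min(1,k^{-2}).$$
The function $\sigma_\delta*h_\delta$ is supported in $B_\delta$ and bounded by $C/|x|$. Lemma 7 and (5.2) therefore give $\int w_\delta\,d(S-\lambda)=O(\delta^{1/2})$. Also $\lim_\ell I(\gamma_{\delta,\ell})=I(\gamma_*)+O(\delta)$. Consequently, for small $\delta$,
$$0\ge\mathcal E_\infty+I(\gamma_*)\ge\limsup_{\ell\to\infty}\Delta_{\delta,\ell}+\tfrac12\int\hat\sigma_\delta\,d(S-S_b)+S_b(\{0\})-C\delta^{1/2}.$$
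Letting $\delta\to0$ gives $\mathcal E_\infty=-I(\gamma_*)$, $S=S_b$ and $S(\{0\})=0$. The same inequality now gives
$$\limsup_{\ell\to\infty}\ \limsup_{a\to0}\ \rho D_{u_{\delta,\ell}}\le C\delta^{1/2}.$$

Insert $\sqrt\rho\,r_\delta=\sqrt\rho\,r_{u_{\delta,\ell}}-\xi(\nabla\psi)$ into (5.5). Let $\ell\to\infty$ and then $\delta\to0$. We obtain
$$\int k^2\hat\varphi\,\big((1+2\gamma_*)\,dS-d\lambda\big)=0$$
for all real even $\varphi\in C_c^\infty$. Hence $S=S_*\lambda$.

The first limit in (7.1) follows from (5.8) and (2.1). For the second, fix $u$ and write $u=u_\delta+\varphi_a/\rho$, where $\varphi_a\to h_\delta-h$. Expand $T_u$ accordingly. Lemma 6, (5.3) and (5.4) give
$$\rho T_u=\int k^2(\gamma-\gamma_\delta)^2(S_*-1)\,d\lambda+O(\delta^{1/2})+o(1).$$
Let $\delta\to0$. ∎

We record a consequence. Suppose $w_a\to w$ locally uniformly off $0$, with $w$ continuous there, bounded supports, and $|w_a|\le C/|x|$. By Lemma 7 we may approximate by smooth functions. Since $S_*-1\in L^2(\lambda)$, we get, uniformly for $|z|\le t_0$,
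$$J(w_a(\cdot+z))\to\int\hat w(S_*-1)\,d\lambda,\qquad\|\xi(w_a(\cdot+z))\|^2,\ \|\xi(w_a)\|_0^2\to\int|\hat w|^2S_*\,d\lambda.\tag{7.2}$$

## 8. Adding a particle

Fix a profile $h$. In (3.1) with $n=N$, take
$$F=F_{\rm s}\Gamma,\qquad\Gamma=1+\sum_j(w_j-\bar w),\qquad w=-\rho^{-1}\big(h-(G-G(t_0))_+\big).$$
By (3.2), (R) and (7.2),
$$\mathbb E_0F^2=1+\rho^{-1}\int\gamma^2S_*\,d\lambda+o(a).\tag{8.1}$$

Expand the numerator, and integrate the cross term in the $y$-gradient by parts. By (3.2), the numerator is at most
$$\mathbb E_0\Big(\Gamma^2\sum_jq_j+\sum_j|\nabla w|_j^2+|\nabla_y\Gamma|^2+(1-F_{\rm s}^2)\Gamma\Delta_y\Gamma+2|\Gamma|\sum_j|\nabla f_{\rm s}|_j|\nabla w|_j\Big).$$
On $B_{t_0}$ we have $|\nabla w|\le Ca$, so the last term is $O(at_0)$ by (R). The measure $\Delta w$ consists of a compactly supported density of size $O(a)$ and a surface measure of mass $O(a)$ on $|x|=t_0$, where $1-f_{\rm s}^2$ vanishes. By (3.2) and (R), the fourth term is $O(t_0^2)$. Both errors are $o(a)$.

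By (5.1), the first term equals
$$\rho\int q(z)\,\mathbb E\big(1+w(z)-\bar w+\sqrt\rho\,\xi(w(\cdot+z))\big)^2dz.$$
On $B_{t_0}$, (2.3) gives $w-\bar w=-a/t_0-c(\gamma)/\rho+o(a)$. By (3.2) and (7.2), the first term is therefore
$$2-\frac{2a}{t_0}+\rho^{-1}\Big(-4c(\gamma)-4\int\gamma(S_*-1)\,d\lambda+2\int\gamma^2S_*\,d\lambda\Big)+o(a).$$

The second and third terms add up to $2\rho\int_\Lambda|\nabla w|^2+\rho^{-1}J(K_a)$, where
$$K_a(x)=\rho^2\int\nabla w(z)\cdot\nabla w(z+x)\,dz.$$
This function has integral zero and satisfies the hypotheses of (7.2). Its limit has Fourier transform $k^2\gamma^2$. By (2.3), these two terms equal
$$\frac{2a}{t_0}+\rho^{-1}\Big(2I(\gamma)+\int k^2\gamma^2(S_*-1)\,d\lambda\Big)+o(a).$$

Add the contributions and divide by (8.1). Using (2.1), we find
$$\begin{aligned}\limsup\rho(\mu_{N+1}-2)&\le\frac{\mathfrak c}{2\pi L_\infty}+\int\Big(\frac2{k^2}-4\gamma S_*+k^2\gamma^2(1+S_*)\Big)d\lambda\\&=\mathcal M+\int k^2(1+S_*)(\gamma-\gamma_*)^2d\lambda.\end{aligned}$$
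By (2.4), this proves the first inequality in (2.2).

## 9. Removing a particle

### A variational inequality

Let $s_i=\nabla_i\log\Psi$, and let $\mathcal F_j$ be generated by all coordinates except $x_j$. Use $(\int\Psi^2dx_N)^{1/2}$ as a trial state for $H_{N-1}$. Its logarithmic derivative in $x_i$ is $\mathbb E(s_i|\mathcal F_N)$. Subtract its energy from $E_N$, and exchange the labels $i$ and $N$. This gives
$$\mu_N\ge\frac{E_N}N+\mathbb E\sum_j\Big(|s-\mathbb E(s|\mathcal F_j)|^2+\tfrac12v_j\Big).$$

Fix two pair functions $u,u'$. Write $b=\nabla u$ and $b'=\nabla u'$, and let $r',D',T'$ be the quantities associated with $u'$. The field $s-b_j'-r'$ is $\mathcal F_j$-measurable. Hence, whenever $\mathbb E(z_j|\mathcal F_j)=0$,
$$\mathbb E|s-\mathbb E(s|\mathcal F_j)|^2\ge\mathbb E\big(2z_j\cdot(b_j'+r')-|z_j|^2\big).$$
Expanding $|s|^2$ gives
$$E_N/N=\mathbb E\sum_j\big(|b_j'|^2+2b_j'\cdot r'+\tfrac12v_j\big)+T'+D'.$$
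Therefore
$$\mu_N\ge2\frac{E_N}N-T'-D'+2\,\mathbb E\Big(r'\cdot\sum_j(z_j-b_j')\Big)-\mathbb E\sum_j|z_j-b_j'|^2.\tag{9.1}$$

### The test fields

**Lemma 11.** *There are fields $z_j$ with $\mathbb E(z_j|\mathcal F_j)=0$ such that*
$$\mathbb E\sum_j|z_j-b_j|^2+\Big|\mathbb E\Big(r'\cdot\sum_j(z_j-b_j)\Big)\Big|\le C_u\big(D'+\sqrt{aD'}\big)+o(a),$$
*where $C_u$ does not depend on $u'$.*

*Proof.* We first show that, for bounded $t\ge t_0$,
$$\mathbb E(\mathcal N_t|r'|^2)\le Cm_tD'+O(a^{10}).\tag{9.2}$$
Let $A=(\sum_j(\chi_{2t})_j-m_{2t})_+$. Then $\mathcal N_t\le m_{2t}+1+A^2$. Both $A$ and $\nabla A$ vanish almost everywhere on $\{\mathcal N_{2t}\le m_{2t}\}$. Since $-\Delta_y\le H_N-E_N+3$, the ground state representation and (4.1) give
$$\int|\nabla_y(A\Psi)|^2\le\mathbb E(|\nabla A|^2+3A^2)=O(a^{10}).$$
Thus $\mathbb E(A^2|s|^2)=O(a^{10})$.

Next, $|Y_{u'}|^2\le\mathcal N_K\sum_j|b_j'|^2$ for a fixed $K$, and $\rho\int f^2|b'|^2=O(1)$. By (R), the factorial moment bounds behind (4.1) persist under the weight $\sum_j|b_j'|^2$, for the particles other than $x_j$. Hence $\mathbb E(A^2|Y_{u'}|^2)=O(a^{10})$. This proves (9.2).

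We now set $z_j=z_{{\rm s},j}+\sum_tz_{t,j}$, following the decomposition (2.5) of $b$.

*The pieces $b_t$.* Let a bar denote the average over $x_j\in y-B_t$, and define
$$z_{t,j}\Psi=(b_t)_j\overline\Psi-(1_{B_t})_j\,\overline{(b_t)_j\Psi}.$$
Then $\int z_{t,j}\Psi^2dx_j=0$. Since $\int b_t=0$,
$$(z_{t,j}-(b_t)_j)\Psi=(b_t)_j(\overline\Psi-\Psi)-(1_{B_t})_j\,\overline{(b_t)_j(\Psi-\overline\Psi)}.$$
By (4.4), $\mathbb E\sum_j|z_{t,j}-(b_t)_j|^2\le C_ua^3m_tt^{-3}$. The square roots of these bounds sum to $o(\sqrt a)$.

By Cauchy–Schwarz and (9.2), the total contribution to the term containing $r'$ is at most
$$C_u\sqrt{aD'}\sum_tam_tt^{-3/2}+o(a)\le C_u\sqrt{aD'}+o(a).$$

*The piece $b_{\rm s}$.* Let $\Psi_j^*$ be $\Psi$ with $x_j$ replaced by $2y-x_j$, and put $z_{{\rm s},j}=(b_{\rm s})_j\Psi_j^*/\Psi$. By oddness, $\int z_{{\rm s},j}\Psi^2dx_j=0$.

Let $b_0=\nabla\log f$ and $W=\min(1,a^2/|x|^2)1_{B_{t_0}}$. Every odd $C^1$ function $\phi$ satisfies
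$$\int_{B_{t_0}}|b_0|^2\phi^2\le C\int W|(\nabla-b_0)\phi|^2.\tag{9.3}$$
Indeed, $b_0$ is radial. The Poincaré inequality on each sphere therefore bounds the spherical integral of $\phi^2/|x|^2$ by that of $|(\nabla-b_0)\phi|^2$. This handles the region $|x|\ge2R$, where $|b_0|\le2a/|x|^2$. For the remaining region, put $\tilde\phi=\chi_{4R}\phi$. The scattering equation gives
$$\int|(\nabla-b_0)\tilde\phi|^2=\int\big(|\nabla\tilde\phi|^2+\tfrac12v\tilde\phi^2\big).$$
Hence $\int|b_0|^2\tilde\phi^2\le4\int|(\nabla-b_0)\tilde\phi|^2$. The derivative of the cutoff is controlled by the same spherical inequality. This proves (9.3).

Apply (9.3) to $\Psi-\Psi_j^*$ as a function of $x_j-y$, and then exchange $x_j$ and $y$. We obtain
$$\mathbb E\sum_j|z_{{\rm s},j}-(b_{\rm s})_j|^2\le C\,\mathbb E\sum_jW_j|s-(b_0)_j|^2.$$
On the support of $W_j$ we have $s-(b_0)_j=r'+\sum_{k\ne j}b_k'+O(a)$. Use (9.2), with $m_{t_0}\le C$, for the first summand. Use (R) and $\rho\int W\le Cat_0$ for the others. The right side is then at most $CD'+o(a)$. Cauchy–Schwarz and (9.2) give the same bound for the term containing $r'$. ∎

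### Conclusion

Write $z_j-b_j'=(z_j-b_j)+(b_j-b_j')$ in (9.1). By (5.3), (5.4) and $S_*\le1$, the limits of
$$\rho\,\mathbb E\sum_j|b_j-b_j'|^2\qquad\text{and}\qquad\rho\|Y_u-Y_{u'}\|^2$$
are both at most $(d(\gamma)+d(\gamma'))^2$. By Proposition 10, $\lim\rho D'\le d(\gamma')^2$. Proposition 10 and Lemma 11 now give
$$\begin{aligned}\liminf\rho\Big(\mu_N-2\frac{N-1}N\Big)\ge{}&-2I(\gamma_*)+\int k^2\gamma'^2(1-S_*)\,d\lambda\\&-C_u\big(d(\gamma')+d(\gamma')^2\big)-C\big(d(\gamma)+d(\gamma')\big)^2.\end{aligned}$$
Using (2.4), let first $d(\gamma')\to0$ and then $d(\gamma)\to0$. By (2.1), the right side tends to
$$-2I(\gamma_*)+\int k^2\gamma_*^2(1-S_*)\,d\lambda=\mathcal M.$$
This proves the second inequality in (2.2), and hence Theorem 1. ∎
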